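# Fisher–Hartwig asymptotics at finite coupling: the conformal scaling limit of the one-dimensional Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the ground state of the Lieb–Liniger gas at every repulsive coupling and every density. All Euclidean multipoint correlation functions of the Bose field, smeared in space, converge to those of the vertex operators of a free massless boson. This holds on the scale of the box and on every smaller diverging scale, including the thermodynamic limit. The limit is conformally covariant. At equal times the result extends the strong Szegő and Fisher–Hartwig formulas from impenetrable to interacting bosons. As applications, we find the joint limit law of the occupation numbers and show that the interacting analogue of the characteristic polynomial converges to Gaussian multiplicative chaos. The proof uses correlation inequalities for two copies of the gas in place of a summation of form factor series.

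## 1. Introduction

Consider $N$ bosons on the circle $\mathbb R/L\mathbb Z$ with the Lieb–Liniger Hamiltonian [LL]
$$H=-\sum_{j}\partial_{x_j}^2+2c\sum_{j<l}\delta(x_j-x_l),\qquad 0<c<\infty .\tag{1.1}$$
Let $\psi_N>0$ be the normalized ground state, $E_N$ its energy, and $\langle\cdot\rangle$ the expectation in $\psi_N$. We write $\Psi^\dagger,\Psi$ for the Bose fields and $\rho(x)=\langle\Psi^\dagger(x)\Psi(0)\rangle$. We fix $c$ and a density $D>0$, and let $L\to\infty$ with $N=DL+O(1)$.

For impenetrable bosons ($c=\infty$), correlation functions are Toeplitz determinants [Le]. If $L=2\pi$ and $\mathcal N(g)=\sum_j g(x_j)$, then
$$\Big\langle\prod_{j=1}^p\Psi^\dagger(x_j)\,e^{i\mathcal N(g)}\prod_{j=1}^p\Psi(y_j)\Big\rangle=\frac{|\Delta(e^{ix})\Delta(e^{iy})|}{(2\pi)^p}\,D_{N-p}\Big(e^{ig}\prod_{j=1}^p|z-e^{ix_j}||z-e^{iy_j}|\Big),\tag{1.2}$$
where $\Delta$ is the Vandermonde product. The large-scale structure of that ground state is therefore given by Fisher–Hartwig asymptotics [Wi]. Claeys and Krasovsky [CK] made these asymptotics uniform for two merging singularities and deduced Dyson's conjecture on the mean number of particles at zero momentum. Fahs [Fa] treated any number of merging singularities up to bounded factors.

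For finite $c$ there is no formula like (1.2). Haldane [Ha] predicted that the whole structure nevertheless survives: at large distances $\Psi$ should be the exponential of a Gaussian free field, with a variance depending on $c/D$. See [BIK, KBI] for the formulation in conformal field theory.

Individual form factors were analyzed in [Sl, K1, SGCI]. Their summation yields the predicted two-point [K2] and multipoint [KKMT] asymptotics, but only under unproved assumptions on the series. Rigorous results for related interacting models include [BFM], on weakly coupled fermions, and [DKLM], on the height function of the six-vertex model. In this paper we prove the prediction for all multipoint functions of (1.1).

### Statement of results

Let $\mathcal K$ be the integral operator on $[-q,q]$ with kernel $c/\big(\pi(c^2+(\lambda-\lambda')^2)\big)$. Determine $q$ and the function $Z$ by
$$Z-\mathcal KZ=1,\qquad \int_{-q}^qZ=2\pi D,$$
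and set
$$K=Z(q)^2>1,\qquad v=\frac{2\pi D}{K},\qquad a=\frac1{2K}<\frac12 .\tag{1.3}$$

We observe the gas on a length scale $\ell$, in one of two regimes.

- **(C), the cylinder.** Here $\ell=L/2\pi$, $X=\mathbb R/2\pi\mathbb Z$, and $d(z,z')=|2\sin\frac{z-z'}2|$.
- **(P), the plane.** Here $\ell\to\infty$ and $\ell/L\to0$ at arbitrary rates, $X=\mathbb R$, and $d(z,z')=|z-z'|$.

We will show that $F_N:=\langle\psi_{N-1},\Psi(0)\psi_N\rangle^2\sim A(2\pi/L)^a$ for a constant $A=A(c,D)>0$. For $f\in C_c^\infty(X)$ put
$$\Phi^+(f)=\sqrt{\ell^a/A}\int f(x)\Psi^\dagger(\ell x)\,dx,\qquad \Phi^-(f)=\sqrt{\ell^a/A}\int f(x)\Psi(\ell x)\,dx .$$
With $\mathcal N$ the number operator, the rescaled Hamiltonian is
$$\mathsf H=\frac\ell v\Big(H-E_N-\tfrac12(E_{N+1}-E_{N-1})(\mathcal N-N)\Big).$$

**Theorem 1.1.** *Let $\sigma_1,\dots,\sigma_{2p}\in\{\pm1\}$ have sum zero. Let $t_1\le\dots\le t_{2p}$ and $f_j\in C_c^\infty(X)$. In both regimes, with $z_j=x_j+it_j$,*
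$$\big\langle\Phi^{\sigma_{2p}}(f_{2p})\,e^{-(t_{2p}-t_{2p-1})\mathsf H}\cdots e^{-(t_2-t_1)\mathsf H}\,\Phi^{\sigma_1}(f_1)\big\rangle\longrightarrow\int_{X^{2p}}\prod_jf_j(x_j)\prod_{j<l}d(z_j,z_l)^{a\sigma_j\sigma_l}\,dx .\tag{1.4}$$

The integral converges. Indeed, by Cauchy's determinant formula and $a<1$,
$$\prod_{j<l}d(z_j,z_l)^{a\sigma_j\sigma_l}\le\operatorname{perm}\big(d(z_j,z_l)^{-a}\big)_{\sigma_j=1,\ \sigma_l=-1}.\tag{1.5}$$

The limit in (1.4) is the correlation function of the vertex operators $:\!e^{i\sigma_j\vartheta(z_j)}\!:$ of a Gaussian free field $\vartheta$. In the plane it is rotation invariant and Möbius covariant, with scaling dimension $a/2$. The two regimes are related by the conformal map $z\mapsto e^{iz}$.

We next include the analogue of the regular part of the symbol. Let $\mathcal T$ be the space of real functions $g$ on $X$ whose Fourier transform $\hat g(k)=\int ge^{-ikx}dx$ is smooth and compactly supported away from $k=0$. Put
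$$\mathcal N(g)=\sum_jg(x_j/\ell),\qquad V(g,g')=\frac K{4\pi^2}\int|k|\,\overline{\hat g(k)}\,\hat g'(k)\,dk,\qquad V(g)=V(g,g).$$
In regime (C) the integral is a sum over $\mathbb Z$. In regime (P) the function $g$ in $\mathcal N(g)$ is periodized.

**Theorem 1.2.** *In both regimes, for $g\in\mathcal T$, $p\ge0$, and $\sigma_j,f_j$ as above,*
$$\Big\langle e^{i\mathcal N(g)}\prod_{j=1}^{2p}\Phi^{\sigma_j}(f_j)\Big\rangle\longrightarrow e^{-V(g)/2}\int\prod_jf_j(x_j)e^{i\sigma_jg(x_j)/2}\prod_{j<l}d(x_j,x_l)^{a\sigma_j\sigma_l}\,dx.\tag{1.6}$$

For $p=0$ this is a strong Szegő theorem. For $p\ge1$ it is the finite-coupling version of the Fisher–Hartwig formula for (1.2).

**Remark 1.3.** The supports of the $f_j$ may overlap, so merging points are included. For $p\ge2$ we prove convergence after smearing in space, and a pointwise bound at equal times by a constant times the permanent in (1.5). We do not prove pointwise convergence for $p\ge2$, or a rate.

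### Applications

Dyson's problem concerns the mean of the number $\mathsf n_k$ of particles with momentum $2\pi k/L$, for $k=0$. Theorem 1.1 gives the joint distribution of these numbers, which was studied within Luttinger liquid theory in [LDDZ]; see also [GADP].

Let $\vartheta$ be the Gaussian field on the circle with covariance $-a\log|e^{ix}-e^{iy}|$. The Fourier coefficients of its imaginary multiplicative chaos [JSW] are
$$\zeta_k=\frac1{2\pi}\int e^{-ikx}:\!e^{i\vartheta(x)}\!:dx .$$

**Corollary 1.4.** *The family $\big(\mathsf n_k/(A(2\pi)^aL^{1-a})\big)_{k\in\mathbb Z}$ converges to $(|\zeta_k|^2)_{k\in\mathbb Z}$ in finite-dimensional distributions and in all joint moments.*

*Proof.* In regime (C) the normalized $\mathsf n_k$ equals $\Phi^+(\bar f)\Phi^-(f)$ with $f=e^{-ikx}/2\pi$. Thus (1.4) gives the joint moments. By (1.5), $\mathbb E|\zeta_k|^{2p}\le C^pp!$, so the moments determine the law. ∎

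For $c=\infty$, the ratio $\psi_{N+1}(x,\cdot)/\psi_N(\cdot)$ is proportional to the modulus of the characteristic polynomial of a random unitary matrix. That polynomial converges to Gaussian multiplicative chaos [We]. The same holds with interaction.

**Corollary 1.5.** *Let $\ell=L/2\pi$, and let $\mathbf y$ have law $\psi_N^2$. The random measures*
$$\sqrt{\frac{N+1}{F_{N+1}}}\;\frac{\psi_{N+1}(\ell x,\mathbf y)}{\psi_N(\mathbf y)}\,dx$$
*on $\mathbb R/2\pi\mathbb Z$ converge in law to $:\!e^{\vartheta(x)}\!:dx$.*

### Outline

Sections 2 and 3 contain all that we take from the Bethe ansatz: the low-lying spectrum and two kinds of form factors. In Section 4 we prove correlation inequalities, which do not use integrability. In Section 5 we use them to compare one ring of length $2L$ with two rings of length $L$. This comparison carries information between scales.

In Section 6 we show that the density is asymptotically Gaussian at every scale. Sections 7 and 8 prove the theorems on the cylinder and in the plane. Constants may depend on $c$, $D$, the test functions, and the bound on $|N-DL|$.

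## 2. Bethe ansatz and the low-lying spectrum

### 2.1. Integral equations

Put $\theta(\lambda)=2\arctan(\lambda/c)$, so that $\mathcal K$ has kernel $\theta'(\lambda-\lambda')/2\pi$ and norm less than one. Let $\varepsilon$ solve $\varepsilon-\mathcal K\varepsilon=\lambda^2-h$, with $h$ chosen so that $\varepsilon(\pm q)=0$. Extend $Z$ and $\varepsilon$ to $\mathbb R$ by their equations. Set $\mathcal E=\frac1{2\pi}\int_{-q}^q\lambda^2Z$ and $\mathsf p(\lambda)=\int_0^\lambda Z$. Then
$$\frac{dD}{dq}=\frac K\pi,\quad \partial_qZ>0,\quad \varepsilon'(\lambda)\ge2\lambda\ \ (\lambda\ge0),\quad \varepsilon'(q)=vZ(q),\quad \frac{d\mathcal E}{dD}=h,\quad \frac{d^2\mathcal E}{dD^2}=\frac{\pi v}K.\tag{2.1}$$

These relations are classical [KBI, Ch. I]. The first two follow by differentiating in $q$. The third follows from $\varepsilon'=(1-\mathcal K)^{-1}2\lambda$, since $\mathcal K$ preserves the odd functions that are positive on $\mathbb R_+$. Pairing $\varepsilon'$ with the equation for $Z'$ gives the fourth. The last two follow from $\mathcal E-hD=\frac1{2\pi}\int_{-q}^q\varepsilon$ and $\partial_h\varepsilon=-Z$.

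### 2.2. Bethe states

For $\lambda\in\mathbb R^n$ let
$$\xi_\lambda(u)=\frac1{2\pi}\Big(Lu+\sum_l\theta(u-\lambda_l)\Big).$$
For every $I\in\mathbb R^n$ the equations $\xi_\lambda(\lambda_j)=I_j$ have a unique solution. The sets of $n$ distinct numbers $I_j\in\mathbb Z+\frac{n+1}2$ label an orthonormal eigenbasis $|\lambda\rangle$ [Do]. The energy is $\sum\lambda_j^2$ and the momentum is $P=\sum\lambda_j=\frac{2\pi}L\sum I_j$. The ground state has $I_j^0=j-\frac{n+1}2$.

The Jacobian of the map $\lambda\mapsto2\pi I$ is the Gaudin matrix
$$(\mathcal G_\lambda)_{jl}=2\pi\xi_\lambda'(\lambda_j)\delta_{jl}-\theta'(\lambda_j-\lambda_l).$$
It is $L$ times the identity plus a graph Laplacian with positive weights, and so is its average along a segment. The inverse of such a matrix is symmetric, with positive entries and row sums $1/L$. Hence the roots increase strictly with each $I_j$, and
$$\|\lambda-\lambda'\|_r\le\frac{2\pi}L\|I-I'\|_r,\qquad r=1,\infty.\tag{2.2}$$

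Take $\mathsf p$ at density $n/L$, assumed to lie in a compact subset of $(0,\infty)$. By the midpoint rule, the points $\mathsf p^{-1}(2\pi I^0_j/L)$ solve the ground state equations up to $O(1/L)$. Thus (2.2) gives, for the ground state,
$$\lambda_j=\mathsf p^{-1}(2\pi I_j^0/L)+O(L^{-2}),\qquad \xi_\lambda=\frac L{2\pi}\mathsf p+O(L^{-1}).\tag{2.3}$$
The second estimate holds on compact sets, with all derivatives.

### 2.3. Energies

Given two partitions $\alpha^\pm$, raise the top entries of $I^0$ by the parts of $\alpha^+$ and lower the bottom entries by the parts of $\alpha^-$. We call the result a *partition state* of size $|\alpha|=|\alpha^+|+|\alpha^-|$.

**Proposition 2.1.** *The following hold locally uniformly in $D>0$, for $1/L\le\eta\le\eta_0$ with $\eta_0$ small.*

*(a) If $N=DL$, then $E_N=L\mathcal E-\pi v/(6L)+O(L^{-2})$.*

*(b) If $N=DL$, a partition state with $|\alpha|\le C\eta L$ has energy*
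$$E=E_N+\frac{2\pi v}L|\alpha|\,(1+O(\eta)).$$
*Every state with $|P|\le\pi D$ and $E\le E_N+\eta$ is of this kind. The gap above $E_N$ in the whole $N$-particle space is $(2\pi v+o(1))/L$.*

*(c) For all $n\le CL$ we have $E_n-hn\ge L(\mathcal E-hD)-O(1/L)$. If moreover $E_n-hn\le L(\mathcal E-hD)+O(1/L)$, then $n=DL+O(1)$.*

*Proof.* Take any Bethe state with $n\le CL$ particles. Write $\xi=\xi_\lambda$, $\gamma=\varepsilon\circ\xi^{-1}$ and $u_\pm=\xi(\pm q)$. Summing the equation for $\varepsilon$ over the roots gives the exact identity
$$E-hn-L(\mathcal E-hD)=\sum_j\gamma(I_j)-\int_{u_-}^{u_+}\gamma .\tag{2.4}$$
Here $\xi'\asymp L$. In the range used below, $\gamma^{(m)}=O(L^{-m})$.

Consider first a partition state with $n=DL$ and $|\alpha|\le C\eta L$. By (2.2) and (2.3), $\xi=L\mathsf p/2\pi+O(\eta)$. Hence $u_\pm=\pm n/2+O(\eta)$ and $\gamma'(u_\pm)=\pm\frac{2\pi v}L(1+O(\eta/L))$. The Euler–Maclaurin formula gives
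$$\sum_j\gamma(I_j^0)-\int_{u_-}^{u_+}\gamma=-\frac{\pi v}{6L}+O(\eta^2/L).$$
Also $\sum_j(\gamma(I_j)-\gamma(I_j^0))=\frac{2\pi v}L|\alpha|(1+O(\eta))$. This proves (a) and the energy formula in (b).

For a general state, let $J$ be the set of points of $\mathbb Z+\frac{n+1}2$ in $[u_-,u_+]$. The right side of (2.4) equals
$$\sum_{u\in I\triangle J}|\gamma(u)|+O(1/L).$$
This proves the first claim of (c).

Suppose that (2.4) is $O(\eta)$. By (2.1), $|\gamma(u)|\ge\operatorname{dist}(u,\{u_\pm\})/(CL)$. So $I\triangle J$ lies within $O(\eta L)$ of $u_\pm$, and $I$ is a partition state translated by some $m_0\in\mathbb Z$. We have $|\gamma'|\asymp1/L$ near $u_\pm$ and $\sum_{I^0+m_0}\gamma\ge\sum_J\gamma$. Hence $|\alpha|=O(\eta L)$.

The translation adds $2\pi m_0/L$ to every root. If $n=DL$ and $|P|\le\pi D$, this forces $m_0=0$. If $n=DL$, $\eta=O(1/L)$ and $m_0\neq0$, the translation raises the energy by $(2\pi vK+o(1))m_0^2/L$. As $K>1$, this completes (b).

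Finally, if $\eta=O(1/L)$, then $n\asymp L$ and $\lambda_n-\lambda_1=2q+O(1/L)$. By (2.2) and (2.3), also $\lambda_n-\lambda_1=2q(n/L)+O(1/L)$. Hence $n=DL+O(1)$. ∎

By (a) and (2.1), for $n/L\to D$,
$$E_{n+1}-2E_n+E_{n-1}=\frac{\pi v+o(1)}{KL}.\tag{2.5}$$
Let $\mathsf H^\circ$ act as $\frac\ell v(H-E_n)$ on each $n$-particle space. On $N+m$ particles, $\mathsf H-\mathsf H^\circ$ is a constant. It tends to $am^2/2$ in regime (C) and to $0$ in regime (P).

## 3. Asymptotics of two form factors

### 3.1. The determinant formula

Let $|\lambda\rangle$ have $N$ particles and $|\mu\rangle$ have $N'$ particles, with no root in common. Take $\mathcal O=\Psi(0)$ if $N'=N-1$, and $\mathcal O=\Psi^\dagger(0)\Psi(0)$ if $N'=N$. Put
$$r_j=\frac{\prod_l(\mu_l-\lambda_j)}{\prod_{l\ne j}(\lambda_l-\lambda_j)},\qquad b_j=\sum_lr_l\,\theta'(\lambda_j-\lambda_l),\qquad \mathcal C(\lambda,\mu)=\frac{|\Delta(\lambda)\Delta(\mu)|}{\prod_{j,l}|\lambda_j-\mu_l|},$$
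$$\mathcal L_{jl}=b_j\delta_{jl}-r_j\theta'(\lambda_j-\lambda_l),\qquad \mathcal M_{jl}=\mathcal L_{jl}+r_j .$$
The formulas of [Sl] for the density and of [KKS], [CCS, (38)–(41)] for the field (see also [K1]), combined with the Gaudin–Korepin norm [KBI], read
$$|\langle\mu|\mathcal O|\lambda\rangle|^2=\frac{\prod_{j<l}((\lambda_j-\lambda_l)^2+c^2)}{\prod_{j<l}((\mu_j-\mu_l)^2+c^2)}\;\mathcal C(\lambda,\mu)^2\,\frac{(\det\mathcal M)^2}{\det\mathcal G_\lambda\det\mathcal G_\mu}.\tag{3.1}$$

The cited papers use other rank-one modifications of $\mathcal L$. To pass to (3.1), note that $\mathcal Lr=0$ and that the columns of $\mathcal L$ sum to zero. Hence $\operatorname{adj}\mathcal L$ is a multiple of $r\mathbf 1^T$. In particular, if $\mathcal L^{(j)}$ omits row and column $j$, then
$$\det\mathcal M=\Big(\sum_lr_l\Big)^2\,\frac{\det\mathcal L^{(j)}}{r_j}.\tag{3.2}$$

From now on $\lambda$ is the ground state. Put
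$$\xi=\xi_\lambda,\qquad \nu=\xi_\lambda-\xi_\mu+\tfrac12(N-N'),\qquad \tau=\sum_j\delta_{\lambda_j}-\sum_j\delta_{\mu_j},\qquad R_j=\frac{\prod_l(\mu_l-\lambda_j+ic)}{\prod_l(\lambda_l-\lambda_j+ic)}.$$
Partial fractions give
$$b_j=-2\operatorname{Im}R_j=2|R_j|\sin\pi\nu(\lambda_j).$$
Apply $\xi$ to the arguments of $\mathcal C$ and collect the smooth factors. Then (3.1) becomes
$$|\langle\mu|\mathcal O|\lambda\rangle|^2=c^{N'-N}e^{-\iint\beta\,d\tau d\tau}\,\mathcal C(\xi(\lambda),\xi(\mu))^2\Big(\frac{\det\mathcal M}{\prod_j|R_j|}\Big)^2\frac{\prod\xi'(\lambda_j)\prod\xi'(\mu_j)}{\det\mathcal G_\lambda\det\mathcal G_\mu},\tag{3.3}$$
where
$$\beta(u,u')=\tfrac12\log\big((u-u')^2+c^2\big)+\log\frac{\xi(u)-\xi(u')}{u-u'}.$$
By (2.3), $\beta-\log N$ converges smoothly on compact sets.

Fredholm determinants of a continuous kernel are continuous under weak convergence of measures with bounded variation on a compact interval. In both cases below this gives
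$$\det\mathcal G_\lambda\sim\det(1-\mathcal K)\prod_j2\pi\xi_\lambda'(\lambda_j),\tag{3.4}$$
and the same for $\mu$.

### 3.2. The field between two ground states

The following asymptotics go back to [SGCI, K1]. We give a proof because we need uniformity in $N$ and $A\neq0$.

**Proposition 3.1.** *There is $A\in(0,\infty)$ such that $F_N\sim A(2\pi/L)^a$, uniformly for $|N-DL|\le L^{2/3}$.*

*Proof.* Write $x\simeq y$ if $x/y$ has a limit in $(0,\infty)$ depending only on $c$ and $D$.

By (2.3), $\nu=\nu_\infty+O(L^{-1/3})$ with all derivatives, where $\nu_\infty=\frac12+\partial_D\mathsf p/2\pi$. By (2.1), $\nu_\infty$ is increasing. Differentiating $\mathsf p(q)=\pi D$ gives
$$\nu_\infty(-q)=1-\nu_\infty(q)=\nu_*:=\frac1{2\sqrt K}.$$
With $\nu_j=\nu(\mu_j)$ we have $\xi(\mu_j)=\xi(\lambda_j)+\nu_j$. So the roots interlace, $r_j>0$, and $\sum r_j=1$.

For smooth $f$, summation by parts gives $\int f\,d\tau\to f(q)-\int_{-q}^qf'\nu_\infty$, and likewise in two variables. Thus $e^{-\iint\beta\,d\tau d\tau}\simeq1/N$.

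The probability measure $\sum r_j\delta_{\lambda_j}$ has Stieltjes transform $\exp(-\int\log(u-z)\,d\tau(u))$. It therefore converges to a probability measure $r_\infty$. Let $b_\infty=\theta'*r_\infty$ and $\mathsf m=r_\infty/b_\infty$. Then $\det\mathcal M/\prod b_j$ tends to $\det(1+T)$, where $T$ has kernel $1-\theta'(u-u')$ on $L^2(\mathsf m)$.

This determinant is nonzero. Suppose $f+Tf=0$. Integration against $r_\infty$ gives $\int f\,d\mathsf m=0$. Then $f/b_\infty$ is harmonic for a strictly positive Markov kernel, hence constant, and so $f=0$.

We also have $\prod_{j\le N}\sin\pi\nu(\lambda_j)\simeq\prod_{j<N}\sin\pi\nu_j$, by convergence of $\int\log\sin\pi\nu\,d\tau$. A Riemann sum gives $\prod\xi_\mu'(\mu_j)\simeq\prod\xi'(\mu_j)$. Now (3.3) yields $F_N\simeq S^2/N$, where
$$S=\mathcal C(\xi(\lambda),\xi(\mu))\prod_{j<N}\frac{\sin\pi\nu_j}\pi=\Gamma(N)\prod_{j<l<N}\Big(1+\frac{\nu_l-\nu_j}{l-j}\Big)\prod_{j<N}\frac{\Gamma(j)\,\Gamma(N-j)}{\Gamma(j+\nu_j)\,\Gamma(N-j+1-\nu_j)} .$$

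Here $\nu_j$ is a smooth function of $j/N$ which converges at rate $L^{-1/3}$. Let $\varpi=\Gamma'/\Gamma$. The logarithm of the double product is $\sum_j\nu_j(\varpi(j)-\varpi(N-j))$ plus a convergent Riemann sum. For the last product use
$$\log\frac{\Gamma(j+\nu)}{\Gamma(j)}=\nu\varpi(j)+\frac{\nu^2}{2j}+O(j^{-2}),$$
with dominated convergence for the remainders. The terms linear in $\nu_j$ cancel. Up to convergent terms,
$$\log S=\sum_{j<N}\Big(\log j-\varpi(j)-\frac{\nu_j^2}{2j}-\frac{(1-\nu_j)^2}{2(N-j)}\Big)=\big(\tfrac12-\nu_*^2\big)\log N .$$
Hence $F_N\simeq N^{-2\nu_*^2}=N^{-a}$. ∎

### 3.3. The density and one particle–hole pair

**Proposition 3.2.** *For each $\delta>0$, uniformly for $1\le m\le L^{1-\delta}$,*
$$\Big\|\sum_je^{2\pi imx_j/L}\,\psi_N\Big\|^2\ge(K-o(1))\,m.$$

*Proof.* For $N-m<j_0\le N$, let $\mu$ be obtained by raising $I^0_{j_0}$ by $m$, keeping the labels. These $m$ states have momentum $P=2\pi\eta$, where $\eta=m/L$. It suffices to show that (3.3) is $(K+o(1))/L^2$ for each of them.

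The shifts $w_j=\mu_j-\lambda_j$ are positive and sum to $P=\sum r_j$. Hence $\nu\asymp\eta$, its derivatives are $O(\eta)$, and $|R_j|=1+O(\eta)$. Also $\iint\beta\,d\tau d\tau=O(\eta^2)$.

With $\nu_j=\nu(\mu_j)$ we have $\xi(\mu_j)-\xi(\lambda_j)=\nu_j+m\delta_{jj_0}$. So $w_j=O(\eta/L)$ for $j\neq j_0$, and $w_{j_0}\sim P/Z(q)$. From $r_j=w_j\prod_{l\ne j}(1+w_l/(\lambda_l-\lambda_j))$ we get $r_{j_0}\sim w_{j_0}$ and
$$\frac{r_j}{b_j}=\frac{1+O(\eta\log L)+O(m/|j-j_0|)}{2\pi\xi'(\lambda_j)},\qquad j\ne j_0 .$$
These errors have total variation $O(\eta\log L)$. Therefore $\det\mathcal L^{(j_0)}\sim\det(1-\mathcal K)\prod_{j\ne j_0}b_j$.

Replacing every $\nu(\lambda_j)$ by $\nu_j$, and every $\xi_\mu'(\mu_j)$ by $\xi'(\mu_j)$, changes the products by a factor $1+O(\eta)$. By (3.2)–(3.4),
$$|\langle\mu|\mathcal O|\lambda\rangle|^2\sim\Big(\frac{P^2}{2\pi r_{j_0}}\Big)^2\,\mathcal C(\xi(\lambda),\xi(\mu))^2\prod_{j\ne j_0}\Big(\frac{\sin\pi\nu_j}\pi\Big)^2.\tag{3.5}$$

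The factor $\mathcal C^2$ is $\prod_j(\nu_j+m\delta_{jj_0})^{-2}$ times a product of cross-ratios over ordered pairs $j\ne l$. For $j,l\neq j_0$ the cross-ratio is
$$\frac{(l-j)(l-j+\nu_l-\nu_j)}{(l-j+\nu_l)(l-j-\nu_j)}=\Big(1-\frac{\nu_j^2}{(l-j)^2}\Big)^{-1}\Big(1+O\Big(\frac{\eta^2}{L|l-j|}\Big)\Big).$$
By Euler's product for the sine, these multiply to $(1+O(\eta^2\log L))\prod_{j\neq j_0}(\pi\nu_j/\sin\pi\nu_j)^2$.

A pair containing $j_0$ gives $1+O\big(m\eta/(|j-j_0|\,|j-j_0-m|)\big)$. These multiply to $1+O(\eta\log L)$. So (3.5) is asymptotic to $P^4/(2\pi mr_{j_0})^2\sim K/L^2$. ∎

## 4. Correlation inequalities

We regard two independent copies of the gas as one gas of bosons with a colour $\alpha\in\{0,1\}$, in which only equal colours interact.

The inequalities below are analogues of those of Newman [Ne] and of Messager and Miracle-Solé [MM] for ferromagnets. Related forms of positivity appear for spinor bosons [KT], in loop representations of spin systems [Ue, Ry], and in the "windability" of vertex models [CLL].

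### 4.1. Pairings

Let $\mathcal I$ be a finite time-ordered set of *sources* $\Psi^\dagger(f)$ and *sinks* $\Psi(f)$, with $0\le f\in L^2$ and times in $[0,T]$. We allow one extra source at time $-\infty$ and one extra sink at time $+\infty$.

Fix $n$. For $S\subset\mathcal I$, let $W(S)$ be the matrix element of the ordered product of the finite-time members of $S$, with evolution $e^{-tH}$ throughout $[0,T]$. The initial state is $\psi_{n+1}$ if $S$ contains the source at $-\infty$, and $\psi_n$ otherwise. The final state is chosen in the same way from the sink at $+\infty$.

A perfect matching $\pi$ of $\mathcal I$ is *compatible* with $S$, written $\pi\sim S$, if $S$ separates every source–source and sink–sink pair of $\pi$ and no source–sink pair.

**Theorem 4.1.** *There are weights $w(\pi)\ge0$ such that, for all $S\subset\mathcal I$,*
$$W(S)\,W(\mathcal I\setminus S)=\sum_{\pi\sim S}w(\pi).\tag{4.1}$$

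*Proof.* The left side is an amplitude of the two-colour gas, in which $S$ specifies the colours of the insertions.

Let $\omega=|01\rangle+|10\rangle$, and let $\mathsf E_{jl}=|\omega\rangle\langle\omega|$ act on the colours of particles $j$ and $l$. Where $x_j=x_l$, a bosonic wave function is symmetric in these two colours. On such functions the interaction therefore equals
$$2c\sum_{j<l}\delta(x_j-x_l)\big(1-\tfrac12\mathsf E_{jl}\big).$$
Use this expression on the unsymmetrized space. Replace $\delta$ by a nonnegative approximate identity. The forms converge in norm on $H^1$, so the semigroups converge. Apply Trotter's formula and expand the exponentials of the $\mathsf E_{jl}$. The semigroup is then a limit of sums of terms, each a positivity preserving spatial operator times a product of $\mathsf E$'s.

For the moment, take as initial and final state the constant function with $n$ particles of each colour. This is a positive multiple of the symmetrization of $\omega^{\otimes n}$. The amplitude is then a limit of nonnegative combinations of colour contraction diagrams.

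Closed loops in a diagram contribute $2$, and the open strands match the insertions. Along a strand, the colour flips exactly when the direction of time reverses. So each diagram is a nonnegative multiple of $\mathbf 1_{\pi\sim S}$ for some $\pi$. These finitely many functions of $S$ generate a closed cone, so the limit lies in that cone.

Finally, send the initial and final times to $\mp\infty$. Represent the extra insertions by $\Psi^\dagger(1)$ and $\Psi(1)$ at those times. The normalizing factors are positive and do not depend on $S$, which gives (4.1). ∎

If there are no insertions at infinite times, we normalize so that $W(\emptyset)=1$. A *pairing term* is a product of two-point functions over a bijection from the sources to the sinks.

**Corollary 4.2.** *(a) For sources $1,2$ and sinks $3,4$, each of the three numbers*
$$W(1234)W(\emptyset),\qquad W(13)W(24),\qquad W(14)W(23)$$
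*is at most the sum of the other two.*

*(b) With finite times only, $0\le W(\mathcal I)\le$ the sum of all pairing terms.*

*(c) With finite times only, let $\mathcal I=\mathcal I_1\sqcup\mathcal I_2$ with both parts neutral. Then $|W(\mathcal I)-W(\mathcal I_1)W(\mathcal I_2)|$ is at most $C_{|\mathcal I|}$ times the sum of the pairing terms that link $\mathcal I_1$ to $\mathcal I_2$.*

*Proof.* (a) There are three matchings, and each of the three numbers is the sum of two different weights.

(b) A matching compatible with $\mathcal I$ pairs a given source $1$ with some sink $j$, and it is then compatible with $\{1,j\}$. So $W(\mathcal I)\le\sum_jW(1j)\,W(\mathcal I\setminus\{1,j\})$. Iterate.

(c) Matchings with no pair joining the two parts cancel in the difference. Any remaining $\pi$ is compatible with $S_0=\mathcal I$ or $S_0=\mathcal I_1$, and has a joining pair $\{j,l\}$. It is then compatible with $S=S_0\triangle\{j,l\}$, so $w(\pi)\le W(S)W(\mathcal I\setminus S)$. Apply (b) to both factors. Since $S\cap\mathcal I_1$ is not neutral, every resulting term links the two parts. ∎

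The corollary extends by continuity to normal ordered pointlike fields at equal times. It also holds in a product of two ground states, since the representations (4.1) can be multiplied.

Let $\rho_n$ be the density matrix of $\psi_n$. Taking two of the four points at infinite times in (a) gives
$$|\rho_{n+1}(x)-\rho_n(x)|\le F_{n+1}.\tag{4.2}$$

### 4.2. A diamagnetic inequality

In each colour variable, pass from the components $u_0,u_1$ to
$$u_+=\frac{u_0+u_1}{\sqrt2},\qquad u_-=\frac{i(u_0-u_1)}{\sqrt2}.$$
The label $s_j=\pm1$ is the eigenvalue of the operator that flips the colour of particle $j$. Let $|u|$ denote the componentwise modulus in this basis.

Where two particles meet, $u_{+-}=u_{-+}$ by symmetry. Hence
$$|u_{00}|^2+|u_{11}|^2=\tfrac12|u_{++}-u_{--}|^2+2|u_{+-}|^2 .\tag{4.3}$$
So passing from $u$ to $|u|$ increases neither the interaction energy nor the kinetic energy.

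**Lemma 4.3.** *The function $\rho$ is nonincreasing on $[0,L/2]$.*

*Proof.* Fold the ring by putting $u_\alpha(y)=\psi_N((-1)^{\alpha_1}y_1,\dots,(-1)^{\alpha_N}y_N)$ for $y\in[0,L/2]^N$. The only boundary condition in the form domain is that $u_s$ vanishes when $s_j=-1$ and $y_j\in\{0,L/2\}$. The modulus preserves this condition.

By (4.3) and uniqueness of the ground state, $u_s\ge0$ for all $s$. Therefore, for $x,x'\in[0,L/2]$,
$$\rho(x-x')-\rho(x+x')=N\sum_{s'}\int u_{-,s'}(x,y)\,u_{-,s'}(x',y)\,dy\ge0 .\qquad∎$$

## 5. Doubling the ring

### 5.1. A bound at macroscopic distances

Let $g$ be smooth on $X$, and rapidly decreasing if $X=\mathbb R$. In the variables $x_j/\ell$, put
$$\mathcal J(g)=[\mathsf H^\circ,\mathcal N(g)]=-\frac1{v\ell}\sum_j\big(2g'\partial_j+g''\big).$$
This operator is antisymmetric, and $\mathcal J(g)\psi_N=\mathsf H^\circ\mathcal N(g)\psi_N$.

**Lemma 5.1.** *In both regimes, $\|(\mathsf H^\circ)^{3/2}\mathcal N(g)\psi_N\|\le C$.*

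*Proof.* Let $\phi_t$ be the flow of $g'(y/\ell)\partial_y$, and let $U_t$ be the induced unitary. Its generator is $\frac v2\mathcal J(g)$. The energy of $U_t\psi_N$ is
$$\sum_j\int\frac1{\phi_t'(y_j)^2}\Big|\partial_j\psi_N-\frac{\phi_t''}{2\phi_t'}(y_j)\,\psi_N\Big|^2+2c\sum_{j<l}\int_{y_j=y_l}\frac{\psi_N^2}{\phi_t'(y_j)} .$$
For $|t|\le1$, the second $t$-derivatives of the coefficients have $L^1$ norm $O(1/\ell)$. By translation invariance, the particle and energy densities are bounded. The energy is minimal at $t=0$, so it is at most $E_N+Ct^2/\ell$.

Thus $\|(\mathsf H^\circ)^{1/2}(U_t-1)\psi_N\|\le C|t|$. Divide by $t$ and use lower semicontinuity. ∎

**Lemma 5.2.** *For each $\delta\in(0,\frac12]$ we have $\rho(\delta L)\le C_\delta L^{-a}$.*

*Proof.* Let $f$ be a probability density with $\|f\|_2\le C$. Put
$$G_n^-=\|e^{-T(H-E_{n-1})/2}\Psi(f)\psi_n\|^2,\qquad G_n^+=\|e^{-T(H-E_{n+1})/2}\Psi^\dagger(f)\psi_n\|^2 .$$
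Apply Corollary 4.2(a) with two points at infinite times. By (2.5), for $|n-DL|\le L^{2/3}$,
$$G_n^-\le F_n+e^{-T/(CL)}G_{n-1}^-,\qquad G_n^+\le F_{n+1}+e^{-T/(CL)}G_{n+1}^+ .$$
Iterate $\lfloor L^{2/3}/2\rfloor$ times, using $G_n^\pm\le C$ and Proposition 3.1. This gives $G_N^\pm\le CL^{1-a}/T$ for $L^{1/2}\le T\le CL$.

Now work in regime (C). Let $f_1$ and $f_2$ be the uniform densities on $[0,\delta L/3]$ and $[2\delta L/3,\delta L]$, and let $O=\Psi^\dagger(f_1)\Psi(f_2)$. By Corollary 4.2(a),
$$\langle O^\dagger e^{-T(H-E_N)}O\rangle-\langle O\rangle^2\le G_N^+G_N^- .$$
Taking $T\asymp L/R$, we obtain
$$\|\mathbf 1_{(0,R]}(\mathsf H^\circ)\,O\psi_N\|\le CRL^{-a}\qquad(R\ge1).$$
For $R\gtrsim L^{1/2}$ this holds simply because $\|O\psi_N\|\le C$ and $a<\frac12$. The same bound holds for $O^\dagger$.

Choose $g$ of mean zero, constant on each of the two supports, and such that $[\mathcal N(g),O]=O$. Then
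$$\langle O\rangle=\langle\mathcal N(g)\psi_N,O\psi_N\rangle-\langle O^\dagger\psi_N,\mathcal N(g)\psi_N\rangle .$$
By Proposition 2.1(b) and Lemma 5.1, the vector $\mathcal N(g)\psi_N$ has no spectrum below $\frac12$, and its part in $[R/2,R]$ has norm $O(R^{-3/2})$. Summing over dyadic $R$ gives $\langle O\rangle\le C_\delta L^{-a}$. Lemma 4.3 finishes the proof. ∎

### 5.2. One long ring and two short rings

Identify a particle at $y+\alpha L$ on the ring of length $2L$ with a particle of colour $\alpha$ at $y\in[0,L)$. Let $u$ be the ground state of the long ring, with $M=2DL+O(1)$ particles. Let $\Omega_n=\psi_n\otimes\psi_{M-n}$ be a product of ground states of the short ring.

**Lemma 5.3.** *There are $k_0$ and $C$, depending only on $c$ and $D$, with the following property. For large $L$ there is $n$ with $|n-M/2|\le k_0$ such that, for every bounded real symmetric function $Y$ of the variables $(y_j,s_j)$,*
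$$|\langle Y\rangle_u-\langle Y\rangle_{\Omega_n}|\le C\big(\operatorname{Var}_uY+\operatorname{Var}_{\Omega_n}Y\big)^{1/2}.$$

*Proof.* In each variable, the components $u_s$ are $L$-periodic or $L$-antiperiodic. So $|u|$ is an admissible state for two short rings.

Take $\mathcal E$, $h$ and $v$ at density $M/2L$, and put $E_*=2L\mathcal E-\pi v/(3L)$. By (4.3) and Proposition 2.1(a), the energy of $|u|$ is at most
$$2L\mathcal E-\frac{\pi v+o(1)}{12L}=E_*+\frac{\pi v+o(1)}{4L}.$$
By Proposition 2.1 and convexity of $\mathcal E$, the spectrum of two short rings with $M$ particles in total lies above $E_*-o(1/L)$. For a suitable $k_0$, it lies above $E_*+\pi v/L$ on the orthogonal complement of the $\Omega_n$ with $|n-M/2|\le k_0$.

Thus $|u|$ has weight at least $\frac34-o(1)$ on the span of these $\Omega_n$. One of them satisfies $|\langle|u|,\Omega_n\rangle|\ge1/C$.

The variable $Y$ has the same law in $u$ and in $|u|$. Apply the Cauchy–Schwarz inequality to
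$$(\langle Y\rangle_u-\langle Y\rangle_{\Omega_n})\langle|u|,\Omega_n\rangle=\big\langle(\langle Y\rangle_u-Y)|u|,\Omega_n\big\rangle+\big\langle|u|,(Y-\langle Y\rangle_{\Omega_n})\Omega_n\big\rangle .\qquad∎$$

We may enlarge $k_0$. The class of systems with $|N-DL|\le2k_0$ is preserved when we pass from the long ring to either short ring, so the lemma can be iterated.

For an even $L$-periodic function $\phi$ we use the observables
$$Y_0=\frac1L\sum_{j\ne l}\phi(y_j-y_l),\qquad Y_1=\frac1L\sum_{j\ne l}\phi(y_j-y_l)\,s_js_l .$$
Let $\Psi_0,\Psi_1$ be the fields of the two colours. Then $Y_0$ is a normal ordered quadratic form in $\Psi_0^\dagger\Psi_0+\Psi_1^\dagger\Psi_1$, and $Y_1$ is one in $\Psi_0^\dagger\Psi_1+\Psi_1^\dagger\Psi_0$.

**Lemma 5.4.** *Suppose that $\rho(y)\le B|y|^{-a}$, with $B\ge1$, in the three ground states of Lemma 5.3. Then, in both $u$ and $\Omega_n$,*
$$\operatorname{Var}Y_0\le CB^2\big(\|\phi\|_1^2+\|\phi\|_2^2\big)L^{-2a}.$$
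*If $\phi$ is the uniform probability density on $\{x\le|y|\le(1+\epsilon)x\}$, with $1\le x\le L/8$ and $0<\epsilon\le1$, then*
$$\operatorname{Var}Y_1\le C_\epsilon B^4(xL)^{-2a}.$$

*Proof.* Split $Y^2$ into terms with four, three and two distinct particles. Bound the first, minus $\langle Y\rangle^2$, by Corollary 4.2(c). Bound the other two by Corollary 4.2(b).

Every two-point factor is at most $C$. A factor joining different points $y_j,y_l$ is also at most $\mathsf b_{jl}=B|y_j-y_l|^{-a}$, with distance taken modulo $L$. Since $2a<1$, the average of $\mathsf b_{jl}^2$ over the ring is at most $CB^2L^{-2a}$.

A linking term has two or four factors between $\{y_1,y_2\}$ and $\{y_3,y_4\}$. For $Y_0$, the linking terms thus contribute at most $CB^2\|\phi\|_1^2L^{-2a}$. The three-particle and two-particle terms contribute at most $C\|\phi\|_1^2/L$ and $C\|\phi\|_2^2/L$.

For $Y_1$, a self-contraction of $\Psi_0^\dagger\Psi_1$ is at most $BL^{-a}$. If there are two linking factors, each of the other two factors is therefore at most $Bx^{-a}$. If there are four, their product is at most $\mathsf b_{13}^2\mathsf b_{24}^2+\mathsf b_{14}^2\mathsf b_{23}^2$. Averaging $\mathsf b_{2l}^2$ over $y_2$ with density $\phi(y_1-y_2)$ gives at most $C_\epsilon B^2x^{-2a}$. Both cases contribute at most $C_\epsilon B^4(xL)^{-2a}$.

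In the same way, the three-particle term is at most $C_\epsilon B^2x^{-2a}/L$, and the two-particle term is at most $C_\epsilon/(xL)$. ∎

### 5.3. The uniform bound

**Proposition 5.5.** *We have $\rho(x)\le Cx^{-a}$ for $0<x\le L/2$.*

*Moreover, let $\phi$ be the uniform density of Lemma 5.4, let $R$ be large, and let $L\ge Rx$. There is a system $(N',L')$ with $Rx\le L'<2Rx$ and $N'=DL'+O(1)$ such that*
$$\Big|\int\phi\,\rho_{N,L}^2-\int\phi\,\rho_{N',L'}^2\Big|\le C_\epsilon R^{-a}x^{-2a}.\tag{5.1}$$

*Proof.* Let $B\ge1$ be the least constant such that $\rho(y)\le B|y|^{-a}$ for all systems in our class with length between a fixed large $L_0$ and some $L_{\max}$. It is finite because $\rho\le N/L$.

By Corollary 4.2(a),
$$\langle Y_1\rangle_u=2\int\phi\,\rho_{M,2L}^2+O(B^2L^{-2a}).$$
By (4.2) and Proposition 3.1,
$$\langle Y_1\rangle_{\Omega_n}=2\int\phi\,\rho_{n,L}\,\rho_{M-n,L}=2\int\phi\,\rho_{n,L}^2+O\big(B(xL)^{-a}\big).$$
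By Lemmas 5.3 and 5.4, halving the ring changes $\int\phi\rho^2$ by at most $C_\epsilon B^2(xL)^{-a}$. Summing over successive halvings gives (5.1) with an extra factor $B^2$.

Take $\epsilon=1$. Lemmas 4.3 and 5.2 give, for $1\le x\le L/R$,
$$x^{2a}\rho(2x)^2\le C_R+CB^2R^{-a}.$$
Smaller $x$ are covered by $\rho\le C$, and larger $x$ by Lemma 5.2. Hence $B^2\le C_R+CB^2R^{-a}$. A large fixed $R$ bounds $B$ independently of $L_{\max}$. ∎

This has three consequences, valid in both regimes.

First, $\|\Phi^\pm(f)\psi_N\|\le C$ and $[\Phi^-(f),\Phi^+(f')]=O(\ell^{a-1})$.

Second, by Corollary 4.2(b), any fixed product of smeared fields and operators $e^{-t\mathsf H}$ maps $\psi_N$ to a vector of bounded norm. We call such vectors *chain vectors*.

Third, the truncated pair correlation
$$\mathsf t(y)=\langle\Psi^\dagger(y)\Psi^\dagger(0)\Psi(0)\Psi(y)\rangle-(N/L)^2$$
satisfies $|\mathsf t|\le\rho^2$ by Corollary 4.2(a). So for smooth rapidly decreasing $f$,
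$$\Big\|\Big(\frac{\mathcal N(f)}\ell-D\int f\Big)\psi_N\Big\|\to0.\tag{5.2}$$

## 6. The density field

Let $\Lambda$ be the Fourier multiplier $|k|$. Everything in this section holds in both regimes, and with $N$ replaced by $N+m$ for fixed $m$.

### 6.1. The density creates a single phonon

**Proposition 6.1.** *For $g\in\mathcal T$ we have $\|\mathcal N(g)\psi_N\|^2\to V(g)$ and*
$$\|(\mathcal J(g)-\mathcal N(\Lambda g))\psi_N\|\to0.$$

*Proof.* We first show that
$$\liminf\|\mathcal N(g)\psi_N\|^2\ge V(g).\tag{6.1}$$
If $L\le2\ell^{3/a}$, this follows from Proposition 3.2, because different momenta are orthogonal.

For larger $L$, let $\phi(y)=\int g(y'/\ell)\,g((y'+y)/\ell)\,dy'$ and $Q(N,L)=\int_{\mathbb R}\phi\,\mathsf t$. Then $\int\phi=0$, and for $L\ge\ell^{3/a}$,
$$\|\mathcal N(g)\psi_N\|^2=D\phi(0)+Q(N,L)+o(1).$$
Use $Y_0$ with the periodization of $\phi$. We have
$$\langle Y_0\rangle_{\Omega_n}=Q(n,L)+Q(M-n,L),\qquad \langle Y_0\rangle_u=2Q(M,2L)+O(\ell^2L^{-2a}),$$
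where the second relation uses $|\mathsf t|\le\rho^2$. By Lemmas 5.3 and 5.4, $Q(M,2L)$ is the average of $Q(n,L)$ and $Q(M-n,L)$ up to $O(\ell^2L^{-a})$. Halve repeatedly until the length lies in $[\ell^{3/a},2\ell^{3/a}]$. The total error is $O(1/\ell)$, which proves (6.1).

Let $\mathsf m$ be the joint spectral measure of $(\mathsf H^\circ,\ell P)$ in the vector $\mathcal N(g)\psi_N$, with variables $(\omega,k)$. Its total mass is $\|\mathcal N(g)\psi_N\|^2$. The $f$-sum rule
$$\langle\mathcal N(f)\mathsf H^\circ\mathcal N(f)\rangle=\frac1{v\ell}\langle\mathcal N(f'^2)\rangle,$$
applied to $f=\Lambda^{-1/2}g$, gives $\int\omega/|k|\,d\mathsf m\to V(g)$.

By Proposition 2.1(b) with $\eta=\ell^{-1/2}$, we have $\omega\ge(1-o(1))|k|$ on the support of $\mathsf m$. Together with (6.1), this shows that the total mass tends to $V(g)$ and that $\int|\omega-|k||\,d\mathsf m\to0$. Lemma 5.1 bounds $\int\omega^3d\mathsf m$. By the Cauchy–Schwarz inequality, $\int(\omega-|k|)^2d\mathsf m\to0$. ∎

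### 6.2. Two differential identities

A *monomial* is a product $\mathsf M=\prod_j\Phi^{\sigma_j}(f_j)$. Conjugation by $e^{i\mathcal N(g)}$ replaces each $f_j$ by $f_je^{i\sigma_jg}$.

**Lemma 6.2.** *Let $\psi=\psi_N$, and let $\psi'$ be the ground state in the sector of $\mathsf M\psi$. For $g\in\mathcal T$,*
$$\langle\psi',e^{i\mathcal N(g)}\mathsf M\psi\rangle=e^{-V(g)/2}\Big\langle\psi',\prod_j\Phi^{\sigma_j}\big(f_je^{i\sigma_jg/2}\big)\psi\Big\rangle+o(1).\tag{6.2}$$

*Proof.* Put $\mathsf B=e^{is\mathcal N(g)}\mathsf Me^{is\mathcal N(g)}$, $w(s)=\langle\psi',\mathsf B\psi\rangle$, and $\mathcal J=\mathcal J(\Lambda^{-1}g)$. The vectors $\mathsf B\psi$ and $\mathsf B^\dagger\psi'$ are bounded.

In $w'(s)$ the operator $\mathcal N(g)$ acts directly on a ground state. By Proposition 6.1 it may be replaced there by $\mathcal J$. As $\mathcal J$ is antisymmetric,
$$w'(s)=-i\langle\psi',[\mathcal J,\mathsf B]\psi\rangle+o(1).$$
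The commutator $[\mathcal J,\mathsf M]$ is $1/\ell$ times a sum of monomials, so it is negligible. Also
$$[\mathcal J,\mathcal N(g)]=-\frac2{v\ell}\,\mathcal N\big(g'\,(\Lambda^{-1}g)'\big).$$
By (5.2), this acts on the ground states as $-2V(g)+o(1)$.

Hence $w'=-4sV(g)w+o(1)$, and $w(\frac12)=e^{-V(g)/2}w(0)+o(1)$. Apply this to the monomial on the right of (6.2). ∎

**Lemma 6.3.** *With $g_t=e^{-t\Lambda}g$,*
$$\big\|e^{-t\mathsf H^\circ}e^{V(g)/2+i\mathcal N(g)}\psi_N-e^{V(g_t)/2+i\mathcal N(g_t)}\psi_N\big\|\to0.$$

*Proof.* We have the exact identity
$$\mathsf H^\circ e^{i\mathcal N(g)}\psi_N=e^{i\mathcal N(g)}\Big(i\mathcal J(g)+\frac{\mathcal N(g'^2)}{v\ell}\Big)\psi_N .$$
By Proposition 6.1 and (5.2), the bracket may be replaced by $i\mathcal N(\Lambda g)+V(g,\Lambda g)$. Thus $(\partial_t+\mathsf H^\circ)e^{V(g_t)/2+i\mathcal N(g_t)}\psi_N$ is bounded in norm and tends to zero. Duhamel's formula gives the claim. ∎

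### 6.3. The limiting Fock space

It suffices to identify all limits along an arbitrary free ultrafilter on a sequence of systems. Bounded sequences of vectors, modulo those whose norm tends to zero, then form a Hilbert space. The operators $T_t=e^{-t\mathsf H^\circ}$ act on it as self-adjoint contractions.

In each sector $N+m$, put
$$\mathfrak e(ig)=e^{V(g)/2+i\mathcal N(g)}\psi_{N+m},\qquad g\in\mathcal T.$$
Let $\mathcal F$ be the closed span of these vectors, and let $\Pi$ be the projection onto $\mathcal F$.

By (6.2), $\langle\mathfrak e(u),\mathfrak e(u')\rangle=e^{V(u,u')}$. So $\mathcal F$ is the symmetric Fock space over the complex Hilbert space generated by $(\mathcal T,V)$. We write $\mathfrak e(u)$ for all its exponential vectors. By Lemma 6.3, $T_t\mathfrak e(u)=\mathfrak e(e^{-t\Lambda}u)$. In particular $T_t$ commutes with $\Pi$.

For a configuration $\mathbf x=(x_j,\sigma_j)_j$ put
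$$g(\mathbf x)=\sum_j\sigma_jg(x_j),\qquad \kappa_x=-\frac1K\log d(\cdot,x),\qquad \kappa_{\mathbf x}=\sum_j\sigma_j\kappa_{x_j}.$$
Then, for $t>0$,
$$V(g,\kappa_{\mathbf x})=\tfrac12g(\mathbf x),\qquad V(\kappa_{\mathbf x},e^{-t\Lambda}\kappa_{\mathbf x'})=-a\sum_{j,l}\sigma_j\sigma_l'\log d^\circ(x_j+it,x_l').\tag{6.3}$$
In regime (C), $d^\circ(z,z')=e^{-|\operatorname{Im}(z-z')|/2}\,d(z,z')$. In regime (P), $d^\circ=d$, and the configurations must be neutral.

Suppose that $\langle\psi',\mathsf M\psi\rangle\to\int\prod f_j(x_j)\,w(\mathbf x)\,d\mathbf x$ for all choices of the $f_j$. We call $w$ the *limit kernel* of $\mathsf M$. Then (6.2) says that
$$T_t\Pi\mathsf M\psi=\int\prod_jf_j(x_j)\,w(\mathbf x)\,\mathfrak e(e^{-t\Lambda}\kappa_{\mathbf x})\,d\mathbf x,\qquad t>0 .\tag{6.4}$$
At $t=0$ such integrals are understood as limits in norm as $t\downarrow0$.

Call a list of charges *exact* if its monomials satisfy $\mathsf M\psi\in\mathcal F$ and have limit kernel $\prod_{j<l}d(x_j,x_l)^{a\sigma_j\sigma_l}$.

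**Lemma 6.4.** *Formula (1.4) holds if its fields can be grouped into consecutive equal-time monomials whose adjoints have exact charge lists.*

*Proof.* Use $T_t$ in place of $e^{-t\mathsf H}$. We claim that each chain vector $b$ built from these monomials, taken at time $t$, satisfies
$$\Pi b=\int\prod_jf_j(x_j)\prod_{j<l}d^\circ(z_j,z_l)^{a\sigma_j\sigma_l}\;\mathfrak e\Big(\sum_j\sigma_je^{-(t-t_j)\Lambda}\kappa_{x_j}\Big)\,dx .\tag{6.5}$$
The right side exists by (6.3), (1.5) and dominated convergence. The formula is preserved by $T_s$.

Let $\mathsf M$ be the next monomial, with test functions $f_j$ and Coulomb product $w$, and let $u=ig$. Commute $e^{i\mathcal N(g)}$ through $\mathsf M^\dagger$ and use exactness and (6.4). This gives
$$\mathsf M^\dagger\mathfrak e(u)=\int\prod_j\bar f_j(x_j)\,w(\mathbf x)\,e^{u(\mathbf x)/2}\,\mathfrak e(u-\kappa_{\mathbf x})\,d\mathbf x\ \in\mathcal F .$$
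Hence $\langle\mathfrak e(u),\mathsf Mb\rangle=\langle\mathsf M^\dagger\mathfrak e(u),\Pi b\rangle$. Evaluating the right side by (6.3) proves (6.5) for $\mathsf Mb$.

Pair the last chain vector with the ground state. It remains to restore the constants $\mathsf H-\mathsf H^\circ$. In regime (C) they give a factor $\exp(-\frac a2\int m(t)^2dt)$, where $m(t)=\sum_{t_j\le t}\sigma_j$. Since
$$\int m(t)^2dt=-\sum_{j<l}\sigma_j\sigma_l|t_j-t_l|,$$
this factor turns $d^\circ$ into $d$. ∎

## 7. The cylinder. Proof of Theorems 1.1 and 1.2 in regime (C)

**Lemma 7.1.** *For every monomial $\mathsf M$ and every $t>0$ we have $T_t\mathsf M\psi\in\mathcal F$.*

*Proof.* The vectors $\ell P\,\mathsf M\psi$ and $\ell P\,\mathfrak e(ig)$ are bounded. So $\mathsf M\psi$ and $\mathcal F$ lie in the limit of the subspaces $\{|P|\le\pi N/L\}$.

By Proposition 2.1(b), the nonzero spectrum of $T_1$ on this limit space consists of the numbers $e^{-|\alpha|}$, one for each pair of partitions. The spectrum of $T_1$ on $\mathcal F$ is the same, with the same finite multiplicities. Thus $T_t$ vanishes on the orthogonal complement of $\mathcal F$ in this space. ∎

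A field could still create a component of infinite energy, which $T_t$ would annihilate. The triangle inequality of Corollary 4.2(a) excludes this.

**Proposition 7.2.** *We have $\ell^a\rho(\ell x)/A\to d(x,0)^{-a}$, locally uniformly on $(0,\pi]$.*

*Proof.* Let $\varrho$ be the limit function. It is monotone by Lemma 4.3 and finite by Proposition 5.5. By Proposition 3.1, the limit kernel of a single field is $1$.

Let $f_1,f_2$ be smooth probability densities concentrated near $x$ and near $0$. Apply Corollary 4.2(a) to four insertions:

- the sink $f_2$ at time $0$;
- the source $f_1$ at time $0$;
- the source $f_1$ at rescaled time $t$;
- the sink at $+\infty$.

In the limit, using (2.5), we get
$$\Big|\langle\Phi^+(f_1)\Phi^-(f_2)\rangle-e^{-at}\big\langle\Phi^-(f_1)\psi_N,T_t\Phi^-(f_2)\psi_N\big\rangle\Big|\le\big\langle\Phi^-(f_1)\psi_{N+1},T_t\Phi^+(f_1)\Phi^-(f_2)\psi_N\big\rangle .$$
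By Lemma 7.1, both terms containing $T_t$ are given by (6.4) and (6.3). Shrink $f_1$ and $f_2$ to point masses, with $x$ a continuity point of $\varrho$. The result is
$$\Big|\varrho(x)-\frac{e^{-at}}{|1-e^{-t+ix}|^{a}}\Big|\le\varrho(x)\,\frac{(1-e^{-t})^a}{|1-e^{-t+ix}|^{a}} .$$
Let $t\downarrow0$. Monotonicity gives local uniformity. ∎

By Propositions 7.2 and 5.5,
$$\|\Phi^\pm(f)\psi\|^2=\iint\bar f(x)f(y)\,d(x,y)^{-a}\,dx\,dy .$$
By (6.4), this is also $\|\Pi\Phi^\pm(f)\psi\|^2$. So a single charge is exact. Lemma 6.4 proves Theorem 1.1 in regime (C), and (6.2) then proves Theorem 1.2.

*Proof of Corollary 1.5.* The integral of $f$ against the random measure equals $(1+o(1))\,\Phi^-(f)\psi_{N+1}/\psi_N$. We have just shown that
$$\Phi^-(f)\psi_{N+1}=\int f(x)\,\mathfrak e(-\kappa_x)\,dx\in\mathcal F .$$
Identify $\mathcal F$ with $L^2$ of the Gaussian limit of the field $\mathcal N$. This vector is then $\int f:\!e^{\vartheta}\!:dx$, with $\vartheta(x)=-\mathcal N(\kappa_x)$. By (6.3), $\vartheta$ has the stated covariance.

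The finite-$N$ variable and its proposed limit are thus approximated in $L^2$ by the same trigonometric polynomials in finitely many $\mathcal N(g)$. These converge in law by (6.2). ∎

## 8. The plane. Proof of Theorems 1.1 and 1.2 in regime (P)

The spectrum is now continuous in the limit, so the counting argument of Lemma 7.1 is not available. Instead we show that the two-point function and the Gaussian law of the density determine all other correlations.

### 8.1. Two points

We claim that
$$\rho(x)\sim Ax^{-a}\qquad\text{as }x\to\infty,\quad x/L\to0 .\tag{8.1}$$
Fix $\epsilon$ and $R$ in (5.1). Proposition 7.2 on the ring of length $L'$ gives
$$x^{2a}\int\phi\,\rho_{N',L'}^2=A^2+O(\epsilon)+O(R^{-2})+o(1).$$
By Lemma 4.3, $\rho((1+\epsilon)x)^2\le\int\phi\rho^2\le\rho(x)^2$. Let $x\to\infty$, then $R\to\infty$, then $\epsilon\to0$. This proves (8.1).

### 8.2. Any number of points at equal times

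By Corollary 4.2(b) and Proposition 5.5, the rescaled $2p$-point functions have a weak limit $W_p$, bounded by a constant times the permanent in (1.5). Let $W_p^0$ be the left side of (1.5). By (8.1), $W_1=W_1^0$.

**Proposition 8.1.** *For every $p$ we have $W_p=W_p^0$ almost everywhere.*

*Proof.* Let $\mathbf x,\mathbf x'$ be configurations of total charge $-1$. Let $W(\mathbf x,\mathbf x')$ be the kernel of the limiting inner product of the corresponding vectors $\mathsf M\psi$ and $\mathsf M'\psi$.

Compute the Gram matrix of the vectors $e^{i\mathcal N(g)}\mathsf M\psi$ by (6.2), and remove the factors that depend on one vector only. It follows that
$$W(\mathbf x,\mathbf x')\exp\big(V(u,u')+\tfrac12\bar u(\mathbf x')+\tfrac12u'(\mathbf x)\big)\tag{8.2}$$
is a positive semidefinite kernel in $(u,\mathbf x)$, for $u\in i\mathcal T$ and smeared $\mathbf x$.

The kernel is entire in $(\bar u,u')$. By Taylor expansion, positivity extends to the complexification of $\mathcal T$. By partitions of unity, $u$ may also depend continuously on $\mathbf x$.

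We choose $u$ so as to cancel the Coulomb factors. Let $\chi$ be an even smooth cutoff equal to $1$ near $0$, and put $\chi_\epsilon(k)=\chi(\epsilon k)-\chi(k/\epsilon)$. Take $u=-\chi_\epsilon(\Lambda)\kappa_{\mathbf x}$. The exponent in (8.2) becomes
$$-\tfrac12\sum_{j,l}\sigma_j\sigma_l'\,\mathsf k_\epsilon(x_j-x_l'),\qquad \hat{\mathsf k}_\epsilon(k)=\big(2\chi_\epsilon(k)-\chi_\epsilon(k)^2\big)\frac{\pi}{K|k|}.$$
After subtracting a constant, $\mathsf k_\epsilon(x)\to-K^{-1}\log|x|$ locally uniformly off $0$, with a uniform lower bound on compact sets. The constant gives a common positive factor, because all total charges are equal.

Smear the points in disjoint intervals, so that only charges of equal sign in $\mathbf x$ and $\mathbf x'$ can meet. By dominated convergence, the kernel
$$\mathcal R(\mathbf x,\mathbf x')=W(\mathbf x,\mathbf x')\prod_{j,l}|x_j-x_l'|^{a\sigma_j\sigma_l'}$$
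is positive semidefinite on such test functions.

On one-point configurations, $\mathcal R\equiv1$ by (8.1). So a one-point test function of integral zero is a null vector. By the Cauchy–Schwarz inequality, $\mathcal R(\mathbf x,y)$ does not depend on the single point $y$.

Take $\mathbf x$ with $2p-1$ points. The last statement says that $W_p/W_p^0$ does not depend on the position of any sink. By Hermitian symmetry the same holds for the sources. Hence $W_p=C_pW_p^0$ for a constant $C_p$.

Let one source $x$ approach one sink $y$, with all other points separated. By Corollary 4.2(c), $W_p-|x-y|^{-a}W_{p-1}$ stays bounded. Since $W_p^0\sim|x-y|^{-a}W_{p-1}^0$, we get $C_p=C_{p-1}=\dots=C_1=1$. ∎

Together with (6.2), this proves Theorem 1.2 in regime (P).

### 8.3. Different times

For a neutral monomial, Proposition 8.1 and (6.4) give $\|\mathsf M\psi\|=\|\Pi\mathsf M\psi\|$. So every neutral charge list is exact. By Lemma 6.4, formula (1.4) holds whenever the total charge inserted at each time is zero.

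We remove this restriction by placing compensating charges far away. By linearity we may assume that all $f_j$ are nonnegative and nonzero. For a neutral collection $\mathcal A$ of insertions, let $r(\mathcal A)$ be the limit of the left side of (1.4) divided by the right side. Let $\mathcal B_R$ be a second neutral collection $\mathcal B$ translated by $R$ in space. We claim that
$$r(\mathcal A\cup\mathcal B_R)\to r(\mathcal A)\,r(\mathcal B)\qquad\text{as }R\to\infty.\tag{8.3}$$

The Coulomb integrals factorize in this limit, by neutrality. For the correlation functions, Corollary 4.2(c) reduces the claim to the decay in $R$ of
$$\big\langle T_t\Phi^\sigma(f)\psi,\ \Phi^\sigma(f'(\cdot-R))\psi\big\rangle .$$
By (8.1), the spectral measure of translations in the vector $\Phi^\sigma(f')\psi$ has a density proportional to $|k|^{a-1}|\hat f'(k)|^2$. The Riemann–Lebesgue lemma gives the decay, and (8.3) follows.

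The *profile* of $\mathcal A$ is the total charge inserted at each time. If $\mathcal A$ and $\mathcal B$ have opposite profiles, the left side of (8.3) equals $1$. So $r(\mathcal A)$ is positive and depends only on the profile. By (8.3) it is multiplicative under addition of profiles. It is also invariant under time shifts.

Let $r_t$ be its value for one source followed, after time $t$, by one sink. The reverse order has value $1/r_t$, and $r_{nt}=r_t^n$. Two-point functions are bounded uniformly in $t$, while the Coulomb integral is at least $C^{-1}(1+t)^{-a}$. Thus
$$r_t^{\pm n}\le C(1+nt)^a\qquad\text{for all }n\ge1,$$
which forces $r_t=1$. These profiles generate all neutral profiles, so $r\equiv1$. This completes the proof of Theorem 1.1. ∎
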